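\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fi}{\mathcal F}
\newcommand{\Qi}{\mathcal Q}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Ni}{\mathcal N}
\newcommand{\di}{\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\title{Continuity of the phase transition and equivalence of finite and infinite survival for contact processes on groups}
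\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
In the two-stage contact process, trees on a grid are born young and must mature before they can reproduce. Krone asked whether such a process survives from a single tree precisely when its upper invariant law is nontrivial. Foxall confirmed this for finite range processes on $\Z^d$. Campailla and Swart recently confirmed it on all countable groups, for parameters off the critical surface. We remove the restriction on the parameters, for arbitrary summable infection rates whose support generates a group that is not locally finite. We do so by proving that the survival probability is continuous, so that critical processes die out. The proof also applies to the classical contact process, and extends the theorem of Bezuidenhout and Grimmett to every infinite Cayley graph.
\end{abstract}

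\tableofcontents

\section{Introduction}

The two-stage contact process of Krone \cite{Kro99} describes a population of trees on a countable grid $\La$. A site is empty, or carries a young tree, or carries an adult tree, and only adults produce offspring. There are two natural notions of survival. The process exhibits \emph{finite survival} if the progeny of a single tree can live forever, and \emph{infinite survival} if its upper invariant law is nontrivial. Duality exchanges the two notions, but it also changes the process, and Krone asked if they are equivalent for one and the same process.

Foxall \cite{Fox15} proved that they are when $\La=\Z^d$ and the infection rates have finite range, using the block construction of \cite{BG90,BG94}. Campailla and Swart \cite{CS26} considered summable rates on an arbitrary countable group. They proved that the two sets of parameters $D_{\rm fin}$ and $D_{\rm inf}$ on which finite and infinite survival occur have the same interior. This leaves out the critical processes. As they point out, even for the classical contact process it has not been known on general groups whether the critical process dies out. This was known for finite range processes on $\Z^d$ \cite{BG90,BG94}, on regular trees \cite{MSZ94}, and on nonamenable groups \cite{Swa09}. Bethuelsen and Namugera \cite{BN26} recently treated long-range processes on $\Z^d$ whose rates are either symmetric and of exact order $|i|^{-\alpha}$ with $\alpha>d$, or $O(|i|^{-\alpha})$ with $\alpha>2d+1$.

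In this paper we prove that $D_{\rm fin}=D_{\rm inf}$ whenever the group generated by the support of the infection rates is not locally finite (Theorem~\ref{T:fininf}). No symmetry or decay of the rates is assumed beyond summability. The result follows from our second main result, Theorem~\ref{T:cont}, which says that the survival probability is continuous in the parameters. The same proof shows that the critical classical contact process dies out on all these groups (Theorem~\ref{T:contact}). This includes amenable groups of intermediate or exponential growth, as well as $\Z^d$ with arbitrary summable rates.

\section{Statement of the results}

\subsection{Definition of the model}

We use the notation of \cite{CS26}. Let $\La$ be a countable group, written multiplicatively, with unit element $0$. Let $\la\colon\La\to[0,\infty)$ satisfy $\la(0)=0$ and $|\la|:=\sum_g\la(g)<\infty$, and put $\la(i,j):=\la(i^{-1}j)$. The parameter space is
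\[
D:=\{p=(\ga,\de_1,\de_1',\de_2):\ga>0,\ \de_1,\de_1',\de_2\ge0\}.
\]
The $(\la,\ga,\de_1,\de'_1,\de_2)$-process $(X_t)_{t\ge0}$ takes values in $\{0,1,2\}^\La$, where $0,1,2$ stand for empty, young, and adult. The state of a site $j$ jumps
\[
\begin{array}{lll}
0\to1\ \text{ at rate }\sum_{i:\,X_t(i)=2}\la(i,j),\quad&
1\to2\ \text{ at rate }\ga,\quad&
2\to1\ \text{ at rate }\de_1',\\[3pt]
1\to0\ \text{ at rate }\de_1+\de_2,&
2\to0\ \text{ at rate }\de_2.&
\end{array}
\]
Krone's two-stage contact process has $\de_1'=0$, and his on-off contact process has $\de_1=0$.

Let $\La_\la$ be the subgroup generated by $\supp\la$, and let $\La_+$ be the set of finite products of elements of $\supp\la$, including the empty product $0$. A group is \emph{locally finite} if all its finitely generated subgroups are finite. Our only assumption is that
\begin{equation}\label{ass}
\La_\la\text{ is not locally finite.}
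\end{equation}
This holds if $\La_\la$ is infinite and finitely generated, or contains an element of infinite order. In particular, it holds for every nonzero $\la$ on a torsion-free group.

\subsection{Finite and infinite survival}

Let $e^\sigma_i$ be the configuration with state $\sigma$ at $i$ and $0$ elsewhere, and let $2_S$ be the configuration with state $2$ on $S$ and $0$ elsewhere. We say that $X$ \emph{survives} if it never hits the empty configuration. Let $\overline\nu$ be the upper invariant law, and set
\[
\theta^\sigma:=\P^{e^\sigma_0}[X\text{ survives}]\quad(\sigma=1,2),\qquad
\vartheta^\sigma:=\overline\nu\{x:x(0)>\sigma\}\quad(\sigma=0,1).
\]
For fixed $\la$, let $D_{\rm fin}:=\{p\in D:\theta^1>0\}$ and $D_{\rm inf}:=\{p\in D:\vartheta^0>0\}$. Since $\ga>0$, one has $\theta^1>0$ if and only if $\theta^2>0$. We need two facts from \cite[Section~2.2]{CS26}. The first is Krone's duality
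\begin{equation}\label{dual}
\vartheta^\sigma(\la,\ga,\de_1,\de'_1,\de_2)=\theta^{2-\sigma}(\la^\dagger,\ga,\de'_1,\de_1,\de_2),\qquad\la^\dagger(g):=\la(g^{-1}).
\end{equation}
The second is \cite[Thm~2.1]{CS26}: the sets $D_{\rm fin}$ and $D_{\rm inf}$ have the same interior in $D$. Here is our first main result.

\begin{theorem}[Finite and infinite survival]\label{T:fininf}
Assume (\ref{ass}). Then $D_{\rm fin}=D_{\rm inf}$, and this set is open in $D$.
\end{theorem}

If $\La_\la$ is finite, then both sets equal $\{\de_2=0,\ \de_1\de_1'=0\}$. Thus $D_{\rm fin}=D_{\rm inf}$ for all finite range processes on all countable groups.

\subsection{Continuity of the phase transition}

Theorem~\ref{T:fininf} is a consequence of our second main result.

\begin{theorem}[Continuity of the phase transition]\label{T:cont}
Assume (\ref{ass}). Then $\theta^1,\theta^2,\vartheta^0$, and $\vartheta^1$ are continuous functions on $D$.
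\end{theorem}

In the classical contact process, trees are adult from birth and die at rate $\de$. Let $\theta(\de)$ be its survival probability from one tree, and let $\de_{\rm c}:=\sup\{\de:\theta(\de)>0\}\le|\la|$.

\begin{theorem}[The critical contact process dies out]\label{T:contact}
Assume (\ref{ass}). Then $\de\mapsto\theta(\de)$ is continuous on $[0,\infty)$. In particular, $\de_{\rm c}>0$ and $\theta(\de_{\rm c})=0$.
\end{theorem}

All the work goes into the following proposition.

\begin{proposition}[Stability of survival]\label{P:stab}
Assume (\ref{ass}). Let $p\in D_{\rm fin}$ and $\eta>0$. Then there is a finite set $S\subset\La_+$ such that $\P^{2_S}[X\text{ survives}]\ge1-\eta$ for all parameters in a neighbourhood of $p$. The same statement holds for the classical contact process.
\end{proposition}

Its proof takes up Sections \ref{S:prelim}--\ref{S:block}. We first deduce the theorems.

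\begin{proof}[Proof of Theorems \ref{T:fininf}--\ref{T:contact}]
A process started with finitely many trees visits finitely many sites in a bounded time interval. By coupling, probabilities of events that concern such an interval are therefore continuous in $p$. Thus $\theta^\sigma$ is an infimum of continuous functions. It is upper semicontinuous, and hence continuous wherever it vanishes.

Let $p\in D_{\rm fin}$, and take $\eta$ and $S$ as in Proposition~\ref{P:stab}. A tree at any site $i$ fills $iS$ with adults in unit time with a fixed positive probability. Hence for $n$ large, the probability that $X_k\ge2_{iS}$ for some $i$ and some integer $k\le n$ exceeds $\theta^\sigma(p)-\eta$. This remains true for $p'$ near $p$, so $\theta^\sigma(p')\ge(1-\eta)(\theta^\sigma(p)-\eta)$. This proves that $\theta^\sigma$ is continuous, and likewise proves Theorem~\ref{T:contact}.

Since $\la^\dagger$ also satisfies (\ref{ass}), formula (\ref{dual}) shows that $\vartheta^\sigma$ is continuous. So $D_{\rm fin}$ and $D_{\rm inf}$ are open. They have the same interior, so they are equal.
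\end{proof}

\subsection{Discussion and outline}

As in \cite{BG90}, we follow the process from one \emph{seed} (a translate of $2_S$) to another, over a time $T$ that is so long that a step rarely fails. The difficulty is that we have no control over the range of dependence of such a step. On most groups, we deal with this by a second moment argument with three ingredients.
\begin{enumerate}
\item We measure dependence by volume. Let $V$ be the least number of sites per unit time to which a step can be confined with good probability. The minimality of $V$ produces a second kind of step, whose endpoint is spread over order $V$ sites.
\item After $n$ such steps the endpoint is spread over order $n^2V$ sites, with constants that do not depend on $T$.
\item A step branches by a definite amount, however small its failure probability is.
\end{enumerate}
In the cases where we cannot prove (ii), the group has a height function, and we use a one-dimensional block construction.

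Several ideas come from earlier work. Seeds, steering, and the use of exits from space-time regions are due to Bezuidenhout, Grimmett, and Gray \cite{BG90,BG94}, and Section~\ref{S:block} is a variation on their method. Second moment proofs of survival in high dimensions go back to \cite{CD83,Gri83}. Ingredient (ii) combines the classical passage from volume growth to heat kernel decay \cite{VSC92} with the structure theorem of Breuillard, Green, and Tao \cite{BGT12}. Ingredient (iii) rests on an inequality of van den Berg and Kahn \cite{BK01,BHK06}, which Liggett and Steif \cite{LS06} used to compare the contact process with product measure. For the two-stage process we can only apply this inequality conditionally, and we pay for the conditioning with a local modification in the spirit of \cite{AG91}. For unoriented bond percolation, the absence of infinite critical clusters on quasi-transitive graphs was recently established in \cite{OAI26}. That proof also separates cases using approximate groups, and also uses \cite{BHK06}. It does not treat oriented models, and we use none of its results.

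Assumption (\ref{ass}) cannot be dropped from Theorem~\ref{T:contact}: on the hierarchical group, $\de_{\rm c}=0$ for rapidly decaying rates \cite{AS10}. We do not know whether $D_{\rm fin}=D_{\rm inf}$ when $\La_\la$ is infinite and locally finite.

Section~\ref{S:prelim} introduces seeds and divides the proof into cases A, B, and C. Section~\ref{S:branch} proves the branching inequality. Section~\ref{S:second} treats cases A and B, and Section~\ref{S:block} treats case C. The appendix contains the group theory.

\section{Preliminaries}\label{S:prelim}

From now on we assume, without loss of generality, that $\La=\La_\la$. We fix $p\in D_{\rm fin}$ and a compact neighbourhood $U$ of $p$ in $D$, and write $\theta:=\theta^1(p)$. \emph{The positive constants $c,C$ may change from line to line, but depend only on $\La,\la,p$, and $U$.} In particular, they do not depend on the quantities $\eps,S,\beta,T,L,V,\ka$ introduced below. For the classical contact process, one should read $e^2_i$ for $e^1_i$ and $\de$ for $\de_2$, and ignore $\ga,\de_1,\de_1'$. The only other change is indicated in Section~\ref{S:branch}.

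\subsection{The graphical representation}

We construct the process from a Poisson set of \emph{marks}. There are \emph{arrows} from $i$ to $j$ at rate $\la(i,j)$, which put a young tree at $j$ if $i$ is adult and $j$ is empty. At each site there are $\ga$-, $\de_1$-, $\de_1'$-, and $\de_2$-marks, at these rates. The first three perform the transitions $1\to2$, $1\to0$, and $2\to1$ when possible, and a $\de_2$-mark empties the site. All these maps are monotone. We write a mark as $(m,t)$, where $t$ is its time and $m$ specifies its kind and location, and we write $r_m(t)$ for its rate.

An arrow is \emph{attached} to its source, and any other mark to its site. Only marks attached to occupied sites have an effect. Arrows and $\ga$-marks are \emph{positive}, and the other marks are \emph{negative}. An event is \emph{increasing} if it is preserved by adding positive marks and removing negative ones. By Harris' inequality, increasing events are positively correlated. For this and for Mecke's formula, see \cite{LP17}.

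Let $\nabla_{m,t}f$ be the change in a square integrable function $f$ of the marks caused by adding $(m,t)$. Let $\Fi_t$ be generated by the marks before time $t$. The Clark--Ocone formula \cite{LP11} says that $f-\E f$ is the integral of $\E[\nabla_{m,t}f\,|\,\Fi_t]$ against the compensated Poisson process. Hence
\begin{equation}\label{var}
\Var(f)=\sum_m\int r_m(t)\,\E\big[\E[\nabla_{m,t}f\,|\,\Fi_t]^2\big]\,\di t.
\end{equation}
By time reversal, (\ref{var}) also holds if we condition on the marks after time $t$ instead.

A \emph{domain} is a family $B=(B_t)_{0\le t\le T}$ of subsets of $\La$ with $B_t=B_{\lfloor t\rfloor}$. We identify a subset of $\La$ with a constant domain. A \emph{tube} is a domain whose \emph{width} $\max_t|B_t|$ is finite. A process \emph{leaves} $B$ if it has a tree outside $B_t$ at some time $t\le T$. In the \emph{restricted process} $X^B$, such trees are removed at once. Thus $X^B$ depends only on marks attached to $B$.

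\subsection{Three cases}

The following consequence of \cite{BGT12} is proved in the appendix.

\begin{lemma}[Growth or a height function]\label{L:group}
A countable group $\La$ that is not locally finite has at least one of the following properties.
\begin{enumerate}
\item There is a finite set $\Sigma_1\subset\La$ such that $|A^5|\ge5^4|A|$ for all finite symmetric $A\supset\Sigma_1$.
\item There are a normal subgroup $\La_0$ of finite index and a nonzero homomorphism $\chi\colon\La_0\to\R$.
\end{enumerate}
\end{lemma}

If (i) holds, then we are in \emph{case A}. We then fix a finite set $\Sigma$ with $0\in\Sigma\subset\La_+$ that generates a subgroup containing $\Sigma_1$.

Otherwise, we fix $\La_0$ and $\chi$ as in (ii). The image of $\La_+$ in the finite group $\La/\La_0$ is a subgroup, and hence is the whole group. So we can fix a finite set $\Sigma$ with $0\in\Sigma\subset\La_+$ that meets every coset of $\La_0$. Choose coset representatives $r$, one of which is $0$. Define $F_0(ir):=\chi(i)$ for $i\in\La_0$, and $F_r(j):=F_0(rj)$. We call the finitely many functions $F_r$ the \emph{height functions}. Each of them satisfies
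\[
F(0)=0,\qquad F(ij)=F(i)+F(j)\qquad(i\in\La_0,\ j\in\La).
\]
The difference $F_0(jg)-F_0(j)$ depends on $j$ only through its coset, so
\[
d(g):=\max_r|F_r(jg)-F_r(j)|
\]
does not depend on $j$. It follows that $d(g^{-1})=d(g)$ and $d(gg')\le d(g)+d(g')$. We call $d(g)$ the \emph{length} of an arrow from $j$ to $jg$, and set $\bar\la(L):=\sum_{g:\,d(g)>L}\la(g)$. We are in \emph{case B} if $\bar\la$ is positive and slowly varying, that is, $\bar\la(2L)/\bar\la(L)\to1$ as $L\to\infty$. Otherwise we are in \emph{case C}.

\subsection{Seeds}

Fix $\eps>0$. By L\'evy's zero-one law, $\P^{X_t}[X\text{ survives}]\to1$ on the event of survival. So we can fix a finite set $S$ with $0\in S\subset\La_+$ such that, at the parameter $p$,
\[
\P^{2_S}[X\text{ survives}]>1-\eps.
\]
We say there is a \emph{seed at $i$} if all sites of $iS$ are adult. Choose a finite set $S^+=\{s_0,\dots,s_n\}\supset\Sigma S$ with $s_0=0$, such that for each $k\ge1$ one has $\la(s_l,s_k)>0$ for some $l<k$. The next lemma allows us to treat the creation of seeds as a single-site event.

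\begin{lemma}[Seed marks]\label{L:seed}
There is a $\beta\in(0,1]$ such that for all parameters in $U$, the marks in a unit time interval can be coupled, in a translation invariant way, to independent rate $\beta$ Poisson processes of \emph{seed marks}, one for each site, with the following property. If $i$ is occupied at the start of the interval and carries a seed mark, then $i\Sigma S$ is filled with adults at the end, even in the process restricted to $iS^+$.
\end{lemma}

\begin{proof}
Divide the interval into $2n+1$ equal parts. Let $H_j$ be the event that $j$ has no negative marks, and that each part contains a $\ga$-mark at $j$ and an arrow from $j$ to $jg$ for each $g\in(S^+)^{-1}S^+\cap\supp\la$. These events are independent, with probability at least some $q\in(0,\frac12]$. If $H_j$ holds for all $j\in iS^+$, then a tree at $i$ fills $iS^+$ with adults.

Independently for each $j$, we can construct independent Bernoulli variables $\zeta_{j,0},\dots,\zeta_{j,n}$ with mean $q/(n+1)$ that all vanish outside $H_j$. The variables $\xi_i:=\prod_k\zeta_{is_k,k}$ are i.i.d., since they have no factors in common. Define $\beta$ by $1-e^{-\beta}=\E\xi_0$, and sample the seed marks so that $i$ carries at least one if and only if $\xi_i=1$.
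\end{proof}

A \emph{round} is a time interval of length $T+1$, in which we use the ordinary marks during the first $T$ time units and only the seed marks during the last one. Together these form a Poisson set. Seed marks count as positive. The \emph{offspring} of a configuration $x$ in a domain $B$ is
\[
O^B(x):=\{j:X^B_T(j)\ne0\text{ and $j$ carries a seed mark}\},
\]
where $X^B$ is started in $x$. We omit $B$ if $B=\La$. If $j\in O^B(x)$, then at time $T+1$ the unrestricted process has a seed at each site of $j\Sigma$.

\begin{lemma}[Long rounds]\label{L:long}
At the parameter $p$, for all $T$ large enough,
\begin{equation}\label{long}
\P[O(2_S)=\emptyset]<\eps\quad\text{and}\quad\P[O(e^1_0)\ne\emptyset]>0.9\,\theta.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to show that for each $k$, the probability of having between $1$ and $k$ trees at time $T$ tends to zero. If $\de_2>0$ or $\de_1\de_1'>0$, then this probability is at most a $k$-dependent multiple of the probability of dying out during $(T,T+1]$. Otherwise, a site that has been adult never becomes empty. Since $\La_+$ is infinite, any tree produces $k+1$ adults in unit time with a fixed positive probability, and the claim follows again.
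\end{proof}

We will often shrink domains. Suppose that $B\subset W$, and that $X^W$ started in $2_S$ leaves $B$ with probability at most $a<1$. Not leaving $B$ is a decreasing event, on which the two restricted processes agree. By Harris' inequality and monotonicity,
\begin{equation}\label{shrink}
\P[O^B(2_S)=\emptyset]\le\frac{\P[O^W(2_S)=\emptyset]}{1-a},\qquad
\P[O^B(e^1_0)\ne\emptyset]\ge\P[O^W(e^1_0)\ne\emptyset]-a.
\end{equation}

In cases B and C, let $\tau_L$ be the first time that an arrow of length greater than $L$ starts from an adult of the process started in $2_S$. This time has no atoms. If $\bar\la$ is positive, then $\tau_L$ is finite on the event of survival, so at the parameter $p$ we can choose $T(L)$ with
\begin{equation}\label{TL}
\P[\tau_L\le T(L)]=\theta/4.
\end{equation}
Since $\P[\tau_L\le t]\to0$ for fixed $t$, we have $T(L)\to\infty$ as $L\to\infty$.

\section{A branching inequality}\label{S:branch}

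If $\mu_0$ is the law of a point selected from a nonempty random set, then the random set hits any given set $A$ with probability at least $\mu_0(A)$. We show that the offspring of a seed does better, by an amount that does not depend on $S$, $\beta$, or $T$.

\begin{proposition}[Branching]\label{P:branch}
There is a $c_0\in(0,1]$, depending only on $|\la|$ and $U$, and for each $\ka>0$ an $\eps(\ka)>0$, depending only on $\ka$, such that the following holds for all parameters in $U$. If $B$ is a tube with $\P[O^B(2_S)=\emptyset]\le\eps(\ka)$, then there is a probability measure $\mu_0$ on $\La$ such that $h(A):=\P[O^B(2_S)\cap A\ne\emptyset]$ satisfies
\begin{equation}\label{branch}
\mu_0(A)\le h(A)\big(1+\ka^2-c_0(1-h(A))\big)\qquad(A\subset\La).
\end{equation}
\end{proposition}

We prepare for the proof with three lemmas. Throughout this section, $O:=O^B(2_S)$.

\subsection{Conditional submodularity}

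The first lemma is a special case of the directed van den Berg--Kahn inequality \cite{BK01,BHK06}. We include a short proof.

\begin{lemma}[Avoidance probabilities]\label{L:BK}
In a finite acyclic directed graph, let the edges be open independently. Let $q(A)$ be the probability that no open path leads from a given set of sources to the vertex set $A$. Then $q$ is log-supermodular, that is, $q(A)q(A')\le q(A\cup A')q(A\cap A')$.
\end{lemma}

\begin{proof}
This is clear if there are no edges. Add the edges one by one, in such an order that $j$ has no outgoing edges yet when $i\to j$ is added. If this edge is open with probability $s$, then the new function is
\[
A\mapsto\sum_{\zeta=0,1}k(1_A(j),\zeta)\,q(A_\zeta),\qquad A_0:=A,\quad A_1:=A\cup\{i\},
\]
where $k(0,0)=1$, $k(0,1)=0$, $k(1,0)=1-s$, and $k(1,1)=s$. Both factors are log-supermodular in $(A,\zeta)$, the second because $q$ is log-supermodular and nonincreasing. By the four functions theorem \cite{AD78}, summing over $\zeta$ preserves log-supermodularity.
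\end{proof}

The two-stage process has a percolation representation with two vertices per site, but a $\de_2$-mark closes two edges at once. To obtain independent edges, we condition on part of the graphical representation.

Split the $\ga$-marks into two Poisson processes of rate $\ga/2$, and call those of the first process \emph{sure}. Generate all other marks, including seed marks, from \emph{tentative} marks of twice the rate, each of which is made \emph{active} by a fair coin. A mark \emph{involves} $j$ if $j$ is its site, source, or target. A tentative $\de_2$-mark at $j$ is \emph{clean} if the most recent earlier sure or tentative mark involving $j$ is a sure one. All tentative marks are called \emph{free}, except for the $\de_2$-marks that are not clean.

Let $\Qi$ be the $\sigma$-field generated by the sure and tentative marks, and by the coins of the marks that are not free. Given $\Qi$, the coins of the free marks are independent and fair. For the classical contact process, all tentative marks are declared free, and one vertex per site is used in the next proof.

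\begin{lemma}[Conditional submodularity]\label{L:submod}
Almost surely, $\phi(A):=-\log\P[O\cap A=\emptyset\,|\,\Qi]$ is a finite, nondecreasing, submodular function of $A\subset B_T$.
\end{lemma}

\begin{proof}
Finiteness holds since $B_T$ carries finitely many tentative seed marks, all of them free. Let $t_0=0$, and let $t_1<\dots<t_n$ be the times in $(0,T]$ that are integers or carry a mark involving a site of $\bigcup_tB_t$. Take vertices $(j,k,\sigma)$ with $j\in B_{t_k}$ and $\sigma=1,2$. Draw edges $(j,k,2)\to(j,k,1)$, and \emph{$\sigma$-edges} $(j,k-1,\sigma)\to(j,k,\sigma)$. Here and below, an edge is omitted if one of its endpoints does not exist. A sure or active mark at time $t_k$ has the following effect:
\begin{itemize}
\item an arrow from $i$ to $j$ opens an extra edge $(i,k-1,2)\to(j,k,1)$;
\item a $\ga$-mark at $j$ opens an extra edge $(j,k-1,1)\to(j,k,2)$;
\item a $\de_1$-mark closes the $1$-edge at its site, a $\de_1'$-mark the $2$-edge, and a $\de_2$-mark both.
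\end{itemize}
With sources $(j,0,2)$, $j\in S$, the vertex $(j,k,\sigma)$ is reached if and only if $X^B_{t_k}(j)\ge\sigma$. Finally, draw an edge from $(j,n,1)$ to a new vertex $j$, open if $j$ has an active seed mark.

Just before a clean $\de_2$-mark, its site cannot be young. We may therefore delete the corresponding $1$-edge whatever the coin shows, without changing the set of reached vertices. Each free coin now affects at most one edge, so Lemma~\ref{L:BK} applies given $\Qi$.
\end{proof}

\subsection{The cost of conditioning}

\begin{lemma}[Conditional variance]\label{L:condvar}
There is a $c_0\in(0,1]$, depending only on $|\la|$ and $U$, such that $f:=1_{\{O\cap A\ne\emptyset\}}$ satisfies $\E[\Var(f\,|\,\Qi)]\ge c_0\Var(f)$ for all $A\subset\La$.
\end{lemma}

\begin{proof}
Let $\Fi_t$ include the tentative marks and their coins. Put $\Delta_m(t):=\E[\nabla_{m,t}f\,|\,\Fi_t]$, where the added mark is active. Let $\iota_m(t)$ be the indicator that a tentative mark $(m,t)$ would be free. In this proof, $r_m(t)$ is the rate of active tentative marks. Set
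\[
\Ii:=\sum_m\int r_m(t)\,\E[\iota_m(t)\Delta_m(t)^2]\,\di t,\qquad
Z:=\sum_{(m,t)\text{ free}}\Delta_m(t)\big(1_{\{(m,t)\text{ active}\}}-\tfrac12\big).
\]
A free coin is independent of $\Qi$ and of the earlier coins, so $\E[Z\,|\,\Qi]=0$. The Clark--Ocone formula and the isometry for compensated Poisson integrals give $\E[fZ]=\E[Z^2]=\Ii/2$. By Cauchy--Schwarz, $\E[\Var(f\,|\,\Qi)]\ge\Ii/2$.

Write $\Delta_j$ and $\iota_j$ when $m$ is the $\de_2$-mark at $j$. By (\ref{var}),
\begin{equation}\label{varsplit}
\Var(f)\le2\Ii+\de_2\sum_j\int_0^T\E[\Delta_j(t)^2]\,\di t.
\end{equation}
We must bound the last term by $C\Ii$. For the classical contact process this is trivial.

Fix $j$ and $t$. Let $I:=(t,t+1]$ if $t\le T-1$, and $I:=(t,T+1]$ otherwise. Let ${\rm Out}(j)$ consist of the arrows from $j$ and the seed marks at $j$. Their total rate is at most $|\la|+1$. We claim that
\begin{equation}\label{surgery}
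|\Delta_j(t)|\le C\int_I\E\Big[\sum_{m\in{\rm Out}(j)}r_m(s)\Delta_m(s)+1_{\{s\le T\}}\iota_j(s)|\Delta_j(s)|\ \Big|\ \Fi_t\Big]\di s.
\end{equation}
Granting this, we square, apply Cauchy--Schwarz, multiply by $\de_2\le C$, integrate over $t$, and sum over $j$. This bounds the last term of (\ref{varsplit}) by $C\Ii$, as required.

To prove (\ref{surgery}), we may assume that $X^B_t(j)\ne0$. Let $f^\circ$ be the value of $f$ after deleting the marks of ${\rm Out}(j)$ in $I$, and let a dagger indicate that a $\de_2$-mark is added at $(j,t)$. Since $f^{\circ\dagger}\le f^\dagger$,
\[
0\le f-f^\dagger\le(f-f^\circ)+(f^\circ-f^{\circ\dagger}).
\]
Restore the deleted marks in chronological order. This writes $f-f^\circ$ as the sum, over these marks $(m,s)$, of $\nabla_{m,s}f$ evaluated without the marks of ${\rm Out}(j)$ in $I\cap[s,\infty)$. Deleting those marks has the same effect in law as conditioning on their absence, which has probability at least $c$. Since $\nabla_{m,s}f\ge0$, Mecke's formula bounds $\E[f-f^\circ\,|\,\Fi_t]$ by the first term in (\ref{surgery}).

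Without the marks of ${\rm Out}(j)$, the site $j$ does not influence other sites during $I$. So $f^\circ=f^{\circ\dagger}$, unless $t\le T-1$ and $j$ belongs to the tube throughout $I$. In that case $f^\circ-f^{\circ\dagger}\le1_\Pi$, where $\Pi$ is the event that resetting the state of $j$ at time $t+1$ to $2$ gives $f^\circ=1$, while resetting it to $0$ gives $f^\circ=0$. The event $\Pi$ does not depend on the marks in $I$ that involve $j$. With probability at least $c$, the only such mark is a sure one in the first half of $I$. If this happens and $\Pi$ holds, then for each $s$ in the second half of $I$, a $\de_2$-mark at $(j,s)$ would be clean and would change $f$ from $1$ to $0$. Hence $\E[\iota_j(s)|\Delta_j(s)|\,|\,\Fi_t]\ge c\,\P[\Pi\,|\,\Fi_t]$ for these $s$. This proves (\ref{surgery}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:branch}]
Write $B_T=\{j_1,\dots,j_n\}$. Define a $\Qi$-measurable measure by
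\[
\varrho(j_k):=\phi(\{j_1,\dots,j_k\})-\phi(\{j_1,\dots,j_{k-1}\}).
\]
Its total mass is $|\varrho|=\phi(B_T)$, and submodularity gives $\varrho(A)\le\phi(A)$ for all $A$. Suppose that $\P[O=\emptyset]\le e^{-2M}$, with $M\ge1$. Since $\E[e^{-|\varrho|}]=\P[O=\emptyset]$, the event $G:=\{|\varrho|\ge M\}$ has probability at least $1-e^{-M}$. Put $\mu_0:=\E[\varrho/|\varrho|\mid G]$.

Fix $A$, and write $\phi=\phi(A)$, $h=h(A)$, and $H:=1-e^{-\phi}=\E[f\,|\,\Qi]$. If $\phi\le\sqrt M$, then $\phi\le(1+\sqrt M)H$. If $\phi>\sqrt M$, then $1\le H^2+4e^{-\sqrt M}H$. Hence
\[
\P[G]\,\mu_0(A)\le\E[1\wedge(\phi/M)]\le\E[H^2]+\Big(\frac{1+\sqrt M}M+4e^{-\sqrt M}\Big)h.
\]
Since $\E[H^2]\le h$, we get $\mu_0(A)\le\E[H^2]+\ka^2h$ for $M$ large, depending only on $\ka$. Finally, Lemma~\ref{L:condvar} gives $\E[H^2]=h-\E[\Var(f\,|\,\Qi)]\le h-c_0h(1-h)$.
\end{proof}

\section{Second moments and survival in cases A and B}\label{S:second}

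\subsection{A finite-size condition}

Fix a small $\ka\in(0,\frac12]$. Take $\eps:=\eps(\ka)/3$ in the choice of $S$.

\begin{lemma}[Finite-size condition]\label{L:fs}
In case A, let $W:=\La$ and let $T$ be large. In case B, let $L$ be large, $W:=\{g:d(g)\le L\}$, and $T:=T(L)$. Then for all parameters in a neighbourhood of $p$,
\begin{equation}\label{fs}
\P[O^W(2_S)=\emptyset]<2\eps\quad\text{and}\quad\P[O^W(e^1_0)\ne\emptyset]>\theta/2.
\end{equation}
In case B, moreover, with probability greater than $\theta/8$ some adult of the process $X^W$ started in $2_S$ emits an arrow of length greater than $L$ by time $T$.
\end{lemma}

\begin{proof}
All inequalities are strict, so it suffices to prove them at $p$. In case A they follow from (\ref{long}). In case B, note that the increments of the successive arrows emitted by adults form an initial segment of an i.i.d.\ sequence with law $\la/|\la|$. The expected total length of those emitted before $\tau_L$ is therefore at most
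\[
\frac1{\bar\la(L)}\sum_{g:\,d(g)\le L}\la(g)d(g)=\frac1{\bar\la(L)}\int_0^L\big(\bar\la(s)-\bar\la(L)\big)\di s=o(L),
\]
by Karamata's theorem. So the probability of leaving $W$ before $\tau_L$ tends to zero as $L\to\infty$. Together with (\ref{TL}), this gives the last claim. It also shows that $W$ is left with probability at most $\theta/3$, so (\ref{fs}) follows from (\ref{long}) and (\ref{shrink}).
\end{proof}

In case B, we also take $L$ so large that $S\cup\Sigma\subset W$ and
\begin{equation}\label{slow}
\bar\la(2s)\ge0.99\,\bar\la(s)\qquad(s\ge L).
\end{equation}
For the rest of this section we fix any parameter in $U$ that satisfies the conclusions of Lemma~\ref{L:fs}. We will show that the process started in $2_S$ survives with probability at least $1-C\ka$.

Let $V$ be the \emph{least} width of a tube in $W$ that the process $X^W$, started in $2_S$, leaves with probability at most $\theta/16$. Such tubes exist, since only finitely many sites are visited by time $T$. Let $B^*$ be one of width $V$. By (\ref{shrink}),
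\begin{equation}\label{Bstar}
\P[O^{B^*}(2_S)=\emptyset]\le\eps(\ka)\quad\text{and}\quad\P[O^{B^*}(e^1_0)\ne\emptyset]\ge\theta/4.
\end{equation}

\subsection{Stationary fields}

A \emph{field} is a square integrable random function $u\colon\La\to\R$ whose law is invariant under left translations. All fields below are jointly invariant. Writing $\|\cdot\|_2$ for the norm of $\ell^2(\La)$, we set
\[
\|u\|^2:=\E[u(0)^2],\qquad\|u\|_*^2:=\sup_{\|w\|_2\le1}\E\Big[\Big(\sum_iw(i)u(i)\Big)^2\Big],
\]
where $w$ is finitely supported. For a subprobability measure $\mu$ on $\La$, put $\mu u(i):=\sum_g\mu(g)u(ig)$. Then $\mu(\mu'u)=(\mu*\mu')u$, and
\begin{equation}\label{norms}
\|\mu u\|\le\|u\|,\qquad\|\mu u\|_*\le\|u\|_*,\qquad\|\mu u\|\le\|\mu\|_2\|u\|_*.
\end{equation}

\begin{lemma}[Covariance bound]\label{L:cov}
Let the field $\zeta$ be a function of a Poisson set of marks and of an independent field $u$, with $\E[\zeta\,|\,u]=0$. Suppose there are sets $B_t$ with $|B_t|\le V$ such that
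\[
a_i(m,t):=\E[\nabla_{m,t}\zeta(i)\mid u,\text{ marks after time }t]
\]
vanishes unless $m$ is attached to a site of $iB_t$. Then $\|\zeta\|_*^2\le V\|\zeta\|^2$.
\end{lemma}

\begin{proof}
For given $(m,t)$, at most $V$ of the $a_i(m,t)$ are nonzero, so $(\sum_iw(i)a_i)^2\le V\sum_iw(i)^2a_i^2$. Now apply the time-reversed form of (\ref{var}), given $u$, to $\sum_iw(i)\zeta(i)$ and to each $\zeta(i)$.
\end{proof}

We will define operators that transport a nonnegative field backward in time. Such an operator $K$ is \emph{admissible} if $Ku(i)>0$ implies that a seed at $i$ at the start of its time interval produces, at the end, a seed at a site where $u>0$. The input $u$ is always independent of the marks in the interval.

Let $\mu_0$ and $h$ be given by Proposition~\ref{P:branch} for the tube $B^*$. Let $O_i$ be the offspring of $2_{iS}$ in $iB^*$. With $0/0:=0$, define
\[
Nu(i):=\mu_0u(i)\,\frac{1_{\{O_i\cap\supp u\ne\emptyset\}}}{h(i^{-1}\supp u)}.
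\]
This operator uses one round and is admissible, and $\E[Nu\,|\,u]=\mu_0u$. Let $N'$ be the same operator for the preceding round, and put $N_2:=N'N$.

\begin{lemma}[The branching operator]\label{L:N}
For each nonnegative field $u$ there is a number $v\ge0$ such that $\zeta:=N_2u-\mu_0^{*2}u$ satisfies
\begin{equation}\label{N2}
\|\zeta\|^2\le v,\qquad\|\zeta\|_*^2\le Vv,\qquad\|N_2u\|^2+c_0v\le(1+2\ka^2)^2\|u\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $A:=\supp u$ and $y:=c_0(1-h(A))\in[0,1]$. By Cauchy--Schwarz, $(\mu_0u(0))^2\le\mu_0(A)\,\mu_0(u^2)(0)$. So (\ref{branch}) gives
\begin{align*}
\E[Nu(0)^2\,|\,u]+c_0\Var(Nu(0)\,|\,u)&=\frac{(\mu_0u(0))^2}{h(A)}(1+y)\\
&\le(1+\ka^2-y)(1+y)\,\mu_0(u^2)(0).
\end{align*}
Taking expectations, $\|Nu\|^2+c_0\|Nu-\mu_0u\|^2\le(1+2\ka^2)\|u\|^2$. Apply this twice, and put
\[
v:=\|Nu-\mu_0u\|^2+\|N'Nu-\mu_0Nu\|^2.
\]
This gives the last inequality in (\ref{N2}). The other two follow from the orthogonal decomposition $\zeta=(N'Nu-\mu_0Nu)+\mu_0(Nu-\mu_0u)$, using (\ref{norms}) and Lemma~\ref{L:cov}.
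\end{proof}

\subsection{Relays}

We have no lower bound on the spread of $\mu_0$, so we need a second operator. It also uses the time interval $(0,2T+2]$. It is a function of the ordinary marks in $(0,2T+1]$ and the seed marks in $(2T+1,2T+2]$.

Given a tree at $j$ at a time $t\le T$, with $n:=\lfloor t\rfloor$, its \emph{continuation} has three stages.
\begin{enumerate}
\item Require that $j$ has no negative marks in $(t,n+1]$.
\item Start the process in $e^1_j$ at time $n+1$, restricted to the corresponding space-time translate of $B^*$. Select a tree $j'$ at time $T+1$.
\item Run a round from $e^1_{j'}$, restricted to the corresponding translate of $B^*$. Select $j''$ from the offspring.
\end{enumerate}
Selections are made in a translation covariant way. By (\ref{Bstar}), all stages succeed with probability at least $c$. There are then seeds at all sites of $j''\Sigma$ at time $2T+2$. Let $\varpi_t$ be the subprobability law of $j^{-1}j''s$ on success, with $s$ uniform on $\Sigma$. Then $\varpi_t\le\varpi^{(n)}$, where $\varpi^{(n)}$ is defined in the same way without stage (i).

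A \emph{stopping rule} consists of a stopping time $\tau\in[0,T]\cup\{\infty\}$ and, if $\tau\le T$, a site $Y$ that is occupied at time $\tau$ in the unrestricted process started in $2_S$. We require that $\P[\tau\le T]\ge\theta/16$, and that $(\tau,Y)$ is determined by the marks up to time $\tau$ that are attached to some tube $B$ of width at most $V$. Let $(\tau_i,Y_i)$ be the translated rule for a seed at $i$.

Let $u_t(j)$ be the average of $u$ over $j''\Sigma$ if the continuation from $(j,t)$ succeeds, and zero otherwise. Let $J$ be the subprobability law of $(\tau,Y)$ on $\{\tau\le T\}$, and let $1_g$ be the point mass at $g$. Define
\[
Ku(i):=z^{-1}1_{\{\tau_i\le T\}}u_{\tau_i}(Y_i),\qquad\nu:=z^{-1}\int J(\di t,\di g)\,1_g*\varpi_t,
\]
where $z\ge c$ makes $\nu$ a probability measure. A \emph{relay} is a convex combination of such operators $K$, and its \emph{law} is the corresponding combination of the measures $\nu$. Relays are admissible, and $\E[Ku\,|\,u]=\nu u$ by the strong Markov property.

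The value $Ku(0)$ may depend on far more than $V$ sites at a given time, since $Y$ is random. Nevertheless, the covariance bound holds.

\begin{lemma}[Covariance of a relay]\label{L:relay}
A relay $K$ with law $\nu$ satisfies
\[
\|Ku\|\le C\|u\|\quad\text{and}\quad\|Ku-\nu u\|_*^2\le CV\|u\|^2.
\]
\end{lemma}

\begin{proof}
By convexity, it suffices to consider one stopping rule. The first bound holds since $zKu(0)$ is zero or an average of values of $u$ at sites that are independent of $u$.

Write $u_t=K_1K_2K_3u$, where the three operators correspond to the three stages. They use disjoint time intervals and do not increase $\|\cdot\|$. Let $\bar K_1,\bar K_2,\bar K_3$ be their means, which act as subprobability measures. Then
\[
u_t-\varpi_tu=(K_1-\bar K_1)K_2K_3u+\bar K_1(K_2-\bar K_2)K_3u+\bar K_1\bar K_2(K_3-\bar K_3)u.
\]
Each stage uses at most $V$ sites at a time. By Lemma~\ref{L:cov} and (\ref{norms}), $\|u_t-\varpi_tu\|_*\le3\sqrt V\|u\|$. It therefore suffices to bound $\|\zeta\|_*$, where
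\[
\zeta(i):=1_{\{\tau_i\le T\}}u_{\tau_i}(Y_i)-\int J(\di t,\di g)\,u_t(ig).
\]
We have $\E[\zeta\,|\,u]=0$ and $\|\zeta\|\le2\|u\|$. Adding a mark $(m,s)$ that is not attached to $iB_s$ does not change $(\tau_i,Y_i)$, and does not change $u_t$ for $t\ge s$. Here $B_s:=\emptyset$ for $s>T$. For $t<s$, given $u$ and the marks after time $s$, the variable $\nabla_{m,s}u_t(j)$ is a function of the marks in $(t,s)$. By the strong Markov property at $\tau_i$, the two terms of $\nabla_{m,s}\zeta(i)$ then have the same conditional expectation. So Lemma~\ref{L:cov} applies to $\zeta$.
\end{proof}

The next lemma is where we use that $V$ is minimal.

\begin{lemma}[A well-spread relay]\label{L:spread}
There is a relay whose law $\nu_1$ satisfies $\|\nu_1\|_2^2\le C/V$ and is supported on $W^3\Sigma$.
\end{lemma}

\begin{proof}
For any probability measure $f$ on $\La$, consider the tube
\[
B_t:=\big\{j\in W:\langle1_j*\varpi^{(\lfloor t\rfloor)},f\rangle>1/V\big\}.
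\]
The inner products sum over $j$ to at most one, so $B$ has width less than $V$. Hence $X^W$, started in $2_S$, leaves $B$ with probability greater than $\theta/16$. Let $\tau$ be the first time it does so, and let $Y\in W\setminus B_\tau$ be a site occupied at that time. This is a stopping rule, and its law $\nu$ satisfies $\langle\nu,f\rangle\le C/V$.

Now choose laws $\nu^1,\dots,\nu^V$ of this form successively, each time taking for $f$ the average of the earlier ones. Then
\[
\|\nu^1+\dots+\nu^V\|_2^2\le V+2\sum_{k<V}kC/V\le CV.
\]
Let $\nu_1$ be their average.
\end{proof}

In case A we put $\nu_2:=\nu_1$. In case B we let $\nu_2$ be the law of the following relay. The time $\tau$ is the first time in $[0,T]$ that an adult of $X^{B^*}$, started in $2_S$, emits an arrow of length greater than $L$, and $Y$ is the target of that arrow. By Lemma~\ref{L:fs} and the choice of $B^*$, we have $\P[\tau\le T]\ge\theta/16$. From now on, $K$ is the average of the two relays, and $\nu:=\frac12(\nu_1+\nu_2)$ is its law.

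\subsection{Decay of convolution powers}

\begin{lemma}[Nash inequality]\label{L:nash}
For every probability measure $f$ on $\La$,
\[
\|f*\nu\|_2^2\le\Big(1-c\big(1\wedge\sqrt V\|f\|_2\big)\Big)\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Put $\ell(g):=\|f*1_g-f\|_2/\|f\|_2$ and $\Ni(r):=\{g:\ell(g)\le r\}$. Then $\ell(g^{-1})=\ell(g)$ and $\ell(gg')\le\ell(g)+\ell(g')$. Since $\sum_g\langle f*1_g,f\rangle=1$, and each term with $g\in\Ni(1)$ is at least $\frac12\|f\|_2^2$, we have $|\Ni(1)|\le2\|f\|_2^{-2}$. It therefore suffices to prove that for all $\alpha>0$ below a small constant,
\begin{equation}\label{goal}
\|f*\nu\|_2^2\ge(1-\alpha)\|f\|_2^2\quad\text{implies}\quad|\Ni(1)|\ge c\,\alpha^{-2}V.
\end{equation}
For any probability measure $\pi$, we have the identity
\begin{equation}\label{ident}
1-\frac{\|f*\pi\|_2^2}{\|f\|_2^2}=\frac12\sum_{g,g'}\pi(g)\pi(g')\,\ell(gg'^{-1})^2.
\end{equation}
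Under the hypothesis of (\ref{goal}), there is thus a $g_0\in\supp\nu_1$ such that
\begin{equation}\label{g0}
\sum_g\nu_q(g)\,\ell(gg_0^{-1})^2\le8\alpha\qquad(q=1,2).
\end{equation}
Let $A_0:=(\supp\nu_1)g_0^{-1}\cap\Ni(4\sqrt\alpha)$. Then $\nu_1(A_0g_0)\ge\frac12$, so $|A_0|\ge cV$ by Cauchy--Schwarz and Lemma~\ref{L:spread}.

\emph{Case A.} The measure $\nu$ is a mixture of uniform laws on sets of the form $g\Sigma$. By convexity, one of these satisfies the hypothesis of (\ref{goal}) in place of $\nu$. For that $g$, (\ref{ident}) gives $\ell(gsg^{-1})\le C\sqrt\alpha$ for all $s\in\Sigma$, and hence, with a larger $C\ge4$, for all $s\in\Sigma_1$. Applying Lemma~\ref{L:group}~(i) to $g^{-1}\Ni(r)g$, we find $|\Ni(5r)|\ge5^4|\Ni(r)|$ for $C\sqrt\alpha\le r\le\frac15$. Iteration gives $|\Ni(1)|\ge c\alpha^{-2}|A_0|$.

\emph{Case B.} A sample $g$ from $\nu_2$ is a product of four elements of $W$ and one increment $g'$, which has law $\la/|\la|$ conditioned on $d(g')>L$. Since $d(g_0)\le4L$, we have $|d(gg_0^{-1})-d(g')|\le8L$. Also, $d\le8L$ on $A_0$.

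Call an integer $n\ge0$ \emph{good} if some $z\in\Ni(\alpha^{1/4})$ satisfies
\begin{equation}\label{good}
2^nL-8L\le d(z)\le2^{n+1}L+8L.
\end{equation}
Let $n'$ be the random index with $2^{n'}L<d(g')\le2^{n'+1}L$. By (\ref{g0}), $n'$ fails to be good with probability at most $8\sqrt\alpha$. By (\ref{slow}), $n'$ is distributed as the first success in a sequence of independent trials with success probabilities at most $0.01$. If there are only $M$ good integers, it follows that $0.99^M\le8\sqrt\alpha$. So for small $\alpha$ there are at least $40\log(1/\alpha)$ good integers.

Let $k:=\lceil2\log_2(1/\alpha)\rceil$. Choose good integers with $n_1\ge6$ and $n_{l+1}\ge n_l+4$, and corresponding elements $z_1,\dots,z_k$ as in (\ref{good}). Then $\frac782^{n_l}L\le d(z_l)\le\frac{17}82^{n_l}L$, and hence
\[
d(z_l)>2\sum_{q<l}d(z_q)+16L.
\]
It follows that the $2^k$ sets $z_k^{a_k}\cdots z_1^{a_1}A_0$, with $a_l\in\{0,1\}$, are disjoint. Indeed, if two of them met, then cancelling common factors on the left would contradict the last inequality at the largest index where they differ. These sets lie in $\Ni(k\alpha^{1/4}+4\sqrt\alpha)\subset\Ni(1)$, which proves (\ref{goal}).
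\end{proof}

We will use the relay with the small weight $\ka$. Set $\mu:=(1-\ka)\mu_0^{*2}+\ka\nu$.

\begin{lemma}[Decay of fluctuations]\label{L:decay}
For every field $\zeta$ and $n\ge0$,
\[
\|\mu^{*n}\zeta\|^2\le\frac C{(1+\ka n)^2}\big(\|\zeta\|^2+V^{-1}\|\zeta\|_*^2\big).
\]
\end{lemma}

\begin{proof}
Assume $n\ge1$. Let $k:=\lceil n/2\rceil$ and $q:=(1-\ka/2)^k$. Expanding the convolution, we write $\mu^{*k}=q\mu'+(1-q)f$, where $\mu'$ is a probability measure and $f$ is a mixture of convolutions that contain a factor $\nu_1$. Thus $\|f\|_2\le\|\nu_1\|_2$, and $y_l:=\sqrt V\|f*\mu^{*l}\|_2\le C$ for all $l$. Lemma~\ref{L:nash} and convexity give $y_{l+1}^2\le y_l^2(1-c\ka y_l)$. Hence $y_{l+1}^{-1}\ge y_l^{-1}+c\ka$, and $y_l\le C/(1+\ka l)$. By (\ref{norms}),
\[
\|\mu^{*n}\zeta\|^2\le q\|\zeta\|^2+y_{n-k}^2V^{-1}\|\zeta\|_*^2,
\]
and $q\le e^{-\ka n/4}$.
\end{proof}

\subsection{Survival}

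The relay creates variance of order $\ka^2$ per step, while Lemma~\ref{L:decay} removes variance on a time scale $1/\ka$. This allows us to bound the second moment.

\begin{proof}[Proof of Proposition~\ref{P:stab} in cases A and B]
Let $u_0:=1$ and
\[
u_{n+1}:=(1-\ka)N_2u_n+\ka Ku_n,
\]
where both operators use the time interval $(-2(n+1)(T+1),-2n(T+1)]$. Then $\E[u_n(0)]=1$. Put $s_n:=\|u_n\|^2$. By admissibility and Cauchy--Schwarz, the process started in $2_S$ is alive at time $2n(T+1)$ with probability at least $1/s_n$.

Let $v_n$ be the number from Lemma~\ref{L:N} for $u=u_n$. Conditioning on $u_n$, and using Lemmas \ref{L:N} and \ref{L:relay}, we obtain
\[
\E[N_2u_n(0)\,Ku_n(0)]\le\|\mu_0^{*2}u_n\|\,\|\nu u_n\|+\sqrt{v_n}\,\|Ku_n\|\le s_n+C\sqrt{v_ns_n}.
\]
Therefore
\begin{align*}
s_{n+1}&\le(1-\ka)^2\big((1+2\ka^2)^2s_n-c_0v_n\big)+2\ka(1-\ka)\big(s_n+C\sqrt{v_ns_n}\big)+C\ka^2s_n\\
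&\le(1+C\ka^2)s_n-\tfrac18c_0v_n.
\end{align*}
Summing over $n<M$ gives
\begin{equation}\label{sumv}
\sum_{n<M}v_n\le C+C\ka^2\sum_{n<M}s_n.
\end{equation}

The fields $\zeta_n:=u_{n+1}-\mu u_n$ are martingale differences, and
\[
u_n=1+\sum_{k<n}\mu^{*(n-1-k)}\zeta_k.
\]
By Lemmas \ref{L:N} and \ref{L:relay}, $\|\zeta_k\|^2+V^{-1}\|\zeta_k\|_*^2\le C(v_k+\ka^2s_k)$. Orthogonality, Lemma~\ref{L:decay}, and (\ref{sumv}) now give
\[
\sum_{n<M}s_n\le M+\frac C\ka\sum_{k<M}(v_k+\ka^2s_k)\le M+\frac C\ka+C\ka\sum_{n<M}s_n.
\]
If $C\ka<1$, it follows that $\liminf_ns_n\le(1-C\ka)^{-1}$. So the process started in $2_S$ survives with probability at least $1-C\ka$. This holds throughout a neighbourhood of $p$, and $\ka$ can be chosen as small as we wish.
\end{proof}

\section{A block construction and survival in case C}\label{S:block}

\subsection{Truncation}

In this section $\eps\le\frac1{20}$ is small and will be chosen at the end. We first work at the parameter $p$.

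\begin{lemma}[Truncation]\label{L:trunc}
There is an $a\in(0,\theta/4]$, not depending on $\eps$, with the following property. For arbitrarily large $L$, there are $T\ge2$ and a height function $F$ such that, after deleting all arrows of length greater than $2L$,
\begin{enumerate}
\item $\P[O(2_S)=\emptyset]\le2\eps$ and $\P[O(e^1_0)\ne\emptyset]\ge\theta/2$;
\item with probability greater than $a$, the process started in $2_S$ has at some time $t\le T$ two trees whose heights differ by more than $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many height functions. So for (ii) it suffices to find, with probability at least $c$, two simultaneous trees $i,j$ with $d(i^{-1}j)>L$.

Suppose first that $\bar\la$ is positive. Since we are not in case B, there are arbitrarily large $L$ with $\bar\la(2L)\le(1-c)\bar\la(L)$. Take $T:=T(L)$. The deletion has no effect on the decreasing event $\{\tau_L>T\}$, so (i) follows from (\ref{long}) and (\ref{TL}) by the argument that gave (\ref{shrink}). With probability at least $c\theta/4$, we have $\tau_L\le T$ and the arrow at time $\tau_L$ is not deleted. Its endpoints are the required trees.

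Otherwise, nothing is deleted when $L$ is large, and (i) holds for large $T$. We claim that $d$ is unbounded on $\La_+$. Given this, any tree creates the required pair in unit time with a fixed positive probability. Such a pair then appears almost surely on the event of survival, and (ii) holds for large $T$.

To prove the claim, note that $\La_1:=\{i\in\La_0:d(i)=0\}$ is normal in $\La$, being the intersection of the conjugates of $\ker\chi$. Also $d(i^n)=nd(i)$ for $i\in\La_0$. If $d$ were bounded on $\La_+$, then $\La_+\cap\La_0\subset\La_1$, so each element of $\La_+$ would have finite order modulo $\La_1$. Then $\La_+$ would map onto $\La/\La_1$. This would give $\La_0=\La_1$, contradicting $\chi\ne0$.
\end{proof}

\subsection{Spread of the height}

A \emph{strip} with radius $R$ and centre $b$ is a domain of the form $B_t=\{i:|F(i)-b(\lfloor t\rfloor)|\le R\}$. The next lemma provides a step whose endpoint can be varied on the scale of its own range of dependence.

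\begin{lemma}[Spread]\label{L:height}
There are a height function $F$, numbers $\rho>0$ and $z\in\R$, and a strip $B'$ of radius $C\rho$ on $[0,3T+3]$ with the following property. Let $O'$ be the set of sites in $\La_0$ at which $X^{B'}$, started in $2_S$, has a seed at time $3T+3$. Then for all parameters in a neighbourhood of $p$,
\begin{equation}\label{height}
\P[O'=\emptyset]\le10\eps,\quad\P[\exists i\in O':F(i)\le z]\ge c,\quad\P[\exists i\in O':F(i)\ge z+c\rho]\ge c.
\end{equation}
\end{lemma}

\begin{proof}
By continuity and monotonicity, it suffices to prove this at $p$, with $9\eps$ in place of $10\eps$, for the truncated process of Lemma~\ref{L:trunc}. We take $L$ large, and in particular $L\ge\max_{S^+}d$.

\emph{A minimal strip.} By Lemma~\ref{L:trunc}~(ii), the process started in $2_S$ leaves every strip of radius $L/2$ on $[0,T]$ with probability greater than $a$. So there is an $R\ge L/3$ such that every strip of radius $R$ is left with probability greater than $a$, while some strip $B$ of radius $2R$ is left with probability at most $a$. Let $b$ be the centre of $B$. By (\ref{shrink}),
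\[
\P[O^B(2_S)=\emptyset]\le3\eps,\qquad\P[O^B(e^1_0)\ne\emptyset]\ge\theta/4.
\]
The second bound forces $|b(0)|\le2R$ and $|b(n+1)-b(n)|\le4R$. Put $b(t):=b(\lfloor t\rfloor)$ on $[0,T]$, and
\[
\Theta:=\max_{s,t\ge0,\ s+t\le T}|b(s)+b(t)-b(s+t)|,\qquad\rho:=R+\Theta.
\]
Extend $b$ by $b(T+t):=b(T)+b(t)$ for $t>0$. Then
\begin{equation}\label{addi}
|b(s)+b(t)-b(s+t)|\le2\Theta\quad(s,t\ge0),\qquad|b(t)|\le CR\quad(0\le t\le2).
\end{equation}
For $s,t\le T<s+t$, the first bound follows by splitting $t=(T-s)+(s+t-T)$.

\emph{Three moves.} All selections below are covariant under $\La_0$.
\begin{itemize}
\item \emph{Docking.} From a tree at any site $j$, produce a tree in $j\Sigma\cap\La_0$ after a prescribed time between $1$ and $2$, along one of finitely many fixed paths. This succeeds with probability at least $c$ and changes heights by at most $C$.
\item A \emph{leg of length $t\le T$}. From a tree at $i\in\La_0$, run the process from $e^1_i$ restricted to $iB$ for a time $t$, select a tree, and dock in unit time. This succeeds with probability at least $c$ and gains height $b(t)+O(R)$.
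\item A \emph{round}. From a tree or seed at $i\in\La_0$, select a site $j$ from the offspring in $iB$, and then a seed in $j\Sigma\cap\La_0$. This succeeds with probability at least $\theta/4$ from a tree, and at least $1-3\eps$ from a seed. It gains height $b(T)+O(R)$.
\end{itemize}
Three successive rounds from $2_S$ succeed with probability at least $1-9\eps$. Let $z_0$ be a median of the final height, given success. We now look for two final heights that are $c\rho$ apart. Let $C_1$ be a large constant.

\emph{The case $\Theta>C_1R$.} Choose $s,t$ that attain $\Theta$. Consider four legs with lengths
\[
(s,\ t,\ T-s-t,\ T-2)\quad\text{or}\quad(s+t,\ 0,\ T-s-t,\ T-2),
\]
followed by a round. Each sequence takes time $3T+3$ and succeeds with probability at least $c$. The final heights lie within $O(R)$ of two numbers that differ by $\Theta$. For $C_1$ large, these two ranges are separated by at least $\Theta/2\ge c\rho$.

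\emph{The case $\Theta\le C_1R$.} For integers $0\le n\le T$, consider two legs of lengths $T-n$ and $T-2$, followed by a round. Started at time $n+2$, this sequence ends at time $3T+3$. Let $M(n)$ be a median of its gain in height, given success. The strip with radius $R$ and centre $n\mapsto z_0-M(n)$ is left with probability greater than $a$. Let $\tau$ be the first time this happens.

Suppose that with probability at least $a/2$ there is a tree above this strip at time $\tau$. Dock from this tree at time $\lfloor\tau\rfloor+2$, and continue with the sequence for $n=\lfloor\tau\rfloor$. With probability at least $c$, we end with a seed at height at least $z_0+R-C\ge z_0+R/2$. On the other hand, three rounds end at height at most $z_0$ with probability at least $\frac14$. If instead the strip is left from below with probability at least $a/2$, we argue symmetrically. Since $R\ge c\rho$, we again have the required separation.

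\emph{Confinement.} Each construction above has a bounded number of moves. By (\ref{addi}), $z_0-M(n)=b(n)+O(\rho)$. A tree that first leaves the strip with this centre lies in $S$, or in the strip at the preceding integer time, or within height $2L\le6R$ of the strip. The creation of seeds changes heights by at most $L$. Using (\ref{addi}) again, we see that every tree used at time $t$ has height within $C\rho$ of $b(\lfloor t\rfloor)$. Let $B'$ be the strip with centre $b$ and this radius.
\end{proof}

\subsection{Comparison with oriented percolation}

\begin{proof}[Proof of Proposition~\ref{P:stab} in case C]
Fix a parameter for which (\ref{height}) holds. An \emph{upward step} from a seed at $i\in\La_0$ runs the process from $2_{iS}$ restricted to $iB'$ for a time $3T+3$, and selects a highest seed in $\La_0$. A \emph{downward step} selects a lowest one. A step fails with probability at most $10\eps$. Otherwise its gain in height is within $C\rho$ of a fixed number $b'$.

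Let $m^+$ and $m^-$ be the mean gains, given success. The last two events in (\ref{height}) are increasing, so Harris' inequality gives $m^+-m^-\ge c\rho$. Put $\bar m:=\frac12(m^++m^-)$ and $w:=\frac14(m^+-m^-)$, so that $c\rho\le w\le C\rho$.

Fix $n\ge8$. For integers $k$ and $l\ge0$ with $k+l$ even, call $(k,l)$ \emph{occupied} if at time $ln(3T+3)$ there is a seed in $\La_0$ whose height is within $nw/2$ of $n(l\bar m+kw)$. Then $(0,0)$ is occupied for the process started in $2_S$. From one such seed, we try to occupy each of $(k\pm1,l+1)$ by a sequence of $n$ steps. The total gain we aim for differs from $n\bar m$ by at most $3nw/2$. By choosing the number of upward steps, we can make the mean gain differ from this aim by at most $2w$. By Chebyshev's inequality, both attempts succeed with conditional probability at least
\begin{equation}\label{succ}
1-20n\eps-C/n,
\end{equation}
given the past.

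The $q$-th step of such an attempt starts at a height within $Cn\rho$ of $n(l\bar m+kw)+qb'$, and uses only marks attached to the corresponding translate of $B'$. Since $w\ge c\rho$, the attempts from $(k,l)$ and $(k',l)$ use marks in disjoint deterministic regions of space-time when $|k-k'|>C$. Declare the attempts from unoccupied points to be successful. Given the past, the success indicators in generation $l$ then form a $C$-dependent family.

By \cite{LSS97}, a $C$-dependent family whose marginals are close enough to one dominates a product measure with any prescribed density less than one. Applying this in each generation, we see that the occupied points dominate the cluster of the origin in oriented site percolation. Choose first $n$ large and then $\eps$ small in (\ref{succ}), so that this cluster is infinite with probability at least $1-\eta$. This completes the proof.
\end{proof}

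\appendix
\section{Groups that are not locally finite}

A \emph{$K$-approximate group} is a finite symmetric set $A\ni0$ such that $A^2\subset ZA$ for some symmetric $Z\subset A^3$ with $|Z|\le K$. We cite the following result from \cite[Thm~1.6]{BGT12}.

\begin{theorem}[Structure of approximate groups]\label{T:BGT}
For each $K$ there is an integer $k$ with the following property. Every $K$-approximate group in a group $\La$ is covered by $k$ left cosets of a subgroup $G$, which has a finite normal subgroup whose quotient is nilpotent, of step at most $k$, and generated by at most $k$ elements.
\end{theorem}

The first paragraph of the following proof is the argument by which Gromov's theorem is derived in \cite{BGT12}.

\begin{proof}[Proof of Lemma~\ref{L:group}]
Suppose that (i) fails. Let $k$ be the constant of Theorem~\ref{T:BGT} for $K=2\cdot5^4$. Let $\Gamma\subset\La$ be a subgroup with a finite symmetric generating set $E\ni0$. There is a finite symmetric $A\supset E^k$ with $|A^5|<5^4|A|$. Choose a maximal $Z\subset A^4$ such that the sets $zA$, $z\in Z$, are disjoint. Then $|Z|\le5^4$ and $A^4\subset ZA^2$, so $A^2$ is a $K$-approximate group. Let $G$ be the subgroup given by Theorem~\ref{T:BGT}. The increasing sets $E^nG$, $0\le n\le k$, each consist of at most $k$ cosets, so two consecutive ones agree, and then they equal $\Gamma G$. Thus $\Gamma\cap G$ has index at most $k$ in $\Gamma$.

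We have shown that every finitely generated subgroup of $\La$ has a finite-by-nilpotent subgroup of index at most $k$, and that the Hirsch lengths of these groups are bounded. Choose a finitely generated subgroup $\Gamma_0$ of maximal Hirsch length. It is infinite, since $\La$ is not locally finite. Let $\Gamma_n\supset\Gamma_0$ be finitely generated subgroups increasing to $\La$. A subgroup of full Hirsch length in a virtually polycyclic group has finite index, so $[\Gamma_n:\Gamma_0]<\infty$.

Let $G_n\subset\Gamma_n$ be finite-by-nilpotent of index at most $k$. An infinite finitely generated nilpotent group has infinite abelianisation, so there is a nonzero homomorphism $\chi_n\colon G_n\to\R$. Let $H$ be the intersection of the finitely many subgroups of index at most $k$ in $\Gamma_0$. Then $H$ is finitely generated, $H\subset G_n$ for all $n$, and every element of $\La$ has a positive power in $H$. In particular, $\chi_n$ does not vanish on $H$. Normalise it so that the maximum of $|\chi_n|$ on a fixed finite generating set of $H$ is one. For each $g\in\La$, the numbers $\chi_n(g)$ are then bounded over those $n$ for which $g\in G_n$.

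By a diagonal argument, we can pass to a subsequence along which the indicators of $G_n$ converge pointwise to the indicator of a subgroup $G_\infty$, and $\chi_n$ converges on $G_\infty$ to a homomorphism $\chi$. By the normalisation, $\chi\ne0$. Among any $k+1$ elements of $\La$, two lie in the same left coset of $G_n$ for infinitely many $n$, so $G_\infty$ has index at most $k$. Let $\La_0$ be the intersection of its conjugates. It is normal and has finite index, so $\chi$ does not vanish on it. This proves (ii).
\end{proof}

\begin{thebibliography}{MSZ94}
\small

\bibitem[AD78]{AD78} R.~Ahlswede and D.E.~Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z.~Wahrsch.\ Verw.\ Gebiete} 43 (1978), 183--185.

\bibitem[AG91]{AG91} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J.~Stat.\ Phys.} 63 (1991), 817--835.

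\bibitem[AS10]{AS10} S.R.~Athreya and J.M.~Swart. Survival of contact processes on the hierarchical group. \emph{Probab.\ Theory Related Fields} 147 (2010), 529--563.

\bibitem[BG90]{BG90} C.~Bezuidenhout and G.~Grimmett. The critical contact process dies out. \emph{Ann.\ Probab.} 18 (1990), 1462--1482.

\bibitem[BG94]{BG94} C.~Bezuidenhout and L.~Gray. Critical attractive spin systems. \emph{Ann.\ Probab.} 22 (1994), 1160--1194.

\bibitem[BGT12]{BGT12} E.~Breuillard, B.~Green, and T.~Tao. The structure of approximate groups. \emph{Publ.\ Math.\ IH\'ES} 116 (2012), 115--221.

\bibitem[BHK06]{BHK06} J.~van den Berg, O.~H\"aggstr\"om, and J.~Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms} 29 (2006), 417--435.

\bibitem[BK01]{BK01} J.~van den Berg and J.~Kahn. A correlation inequality for connection events in percolation. \emph{Ann.\ Probab.} 29 (2001), 123--126.

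\bibitem[BN26]{BN26} S.A.~Bethuelsen and F.~Namugera. The truncation property and continuity for the long-range contact process on $\Z^d$. Preprint, arXiv:2604.15753, 2026.

\bibitem[CD83]{CD83} J.T.~Cox and R.~Durrett. Oriented percolation in dimensions $d\ge4$: bounds and asymptotic formulas. \emph{Math.\ Proc.\ Cambridge Philos.\ Soc.} 93 (1983), 151--162.

\bibitem[CS26]{CS26} C.~Campailla and J.M.~Swart. Equivalence of finite and infinite survival and sharpness of the phase transition for additive particle systems. Preprint, arXiv:2611.11441, 2026.

\bibitem[Fox15]{Fox15} E.~Foxall. New results for the two-stage contact process. \emph{J.~Appl.\ Probab.} 52 (2015), 258--268.

\bibitem[Gri83]{Gri83} D.~Griffeath. The binary contact path process. \emph{Ann.\ Probab.} 11 (1983), 692--705.

\bibitem[Kro99]{Kro99} S.M.~Krone. The two-stage contact process. \emph{Ann.\ Appl.\ Probab.} 9 (1999), 331--351.

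\bibitem[LP11]{LP11} G.~Last and M.D.~Penrose. Martingale representation for Poisson processes with applications to minimal variance hedging. \emph{Stochastic Process.\ Appl.} 121 (2011), 1588--1606.

\bibitem[LP17]{LP17} G.~Last and M.D.~Penrose. \emph{Lectures on the Poisson Process.} Cambridge University Press, 2017.

\bibitem[LS06]{LS06} T.M.~Liggett and J.E.~Steif. Stochastic domination: the contact process, Ising models and FKG measures. \emph{Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.} 42 (2006), 223--243.

\bibitem[LSS97]{LSS97} T.M.~Liggett, R.H.~Schonmann, and A.M.~Stacey. Domination by product measures. \emph{Ann.\ Probab.} 25 (1997), 71--95.

\bibitem[MSZ94]{MSZ94} G.J.~Morrow, R.B.~Schinazi, and Y.~Zhang. The critical contact process on a homogeneous tree. \emph{J.~Appl.\ Probab.} 31 (1994), 250--255.

\bibitem[OAI26]{OAI26} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, \texttt{github.com/openai/math}, 2026.

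\bibitem[Swa09]{Swa09} J.M.~Swart. The contact process seen from a typical infected site. \emph{J.~Theoret.\ Probab.} 22 (2009), 711--740.

\bibitem[VSC92]{VSC92} N.Th.~Varopoulos, L.~Saloff-Coste, and T.~Coulhon. \emph{Analysis and Geometry on Groups.} Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
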